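\documentclass[11pt]{amsart}
\usepackage{amssymb,fullpage}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\gf{\mathbb{K}}
\def\Hess{\operatorname{Hess}}
\def\tr{\operatorname{tr}}
\def\ve{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}

\title{Concurrent normals of convex bodies:\\ a microlocal bound and a counterexample}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We disprove the concurrent normals conjecture: for every sufficiently large $n$ there is an analytic convex body in $\R^n$ such that no point lies on $2n$ of its normals. The example comes from a study of the torsion of the sheaf on $\R^n\times\R$ which Tamarkin's construction associates with the family of normals. The same study shows that every smooth body of positive curvature in dimension at least five has ten concurrent normals, counted with multiplicity.
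\end{abstract}

\maketitle

\section{Introduction}

Let $K\subset\R^n$ be a convex body and $x$ a point of its boundary. A {\em normal} of $K$ at $x$ is a line through $x$ orthogonal to a supporting hyperplane at $x$. Normals are counted by their feet $x$. The center of an ellipsoid with distinct axes lies on $2n$ normals. The {\em concurrent normals conjecture} (see \cite[A3]{CFG}) asserts that every convex body in $\R^n$ has an interior point which lies on at least $2n$ normals.

For centrally symmetric bodies this follows from Lusternik--Schnirelmann theory. The conjecture was proved by Heil for $n\leq 3$ \cite{H1,H2}, and by Pardon for $n=4$ and $C^{1,1}$ boundary \cite{P}. It holds for most bodies in the sense of Baire category \cite{Z}. To our knowledge it has been open for every $n\geq5$, where the general results produce six concurrent normals (see \cite{H2,MM,GP}).

We show that the conjecture is false (Theorem \ref{main}).

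\smallskip
{\em For every $d$ and all sufficiently large $n$ there is a convex body in $\R^n$, with real analytic boundary of positive curvature, such that no point of $\R^n$ lies on more than $2n-d$ of its normals.}
\smallskip

Our starting point is Tamarkin's idea \cite{T} of describing a non-conic subset of a cotangent bundle by a sheaf in one more variable, and of reading intersection properties from the torsion of this sheaf. The pairs $(y,u)$ such that $y$ lies on the normal with outer unit vector $u$ form a Lagrangian submanifold $\Gamma\subset T^*\R^n$. It carries a sheaf $F$ on $\R^n\times\R$, which is the Fourier transform, in the sense of \cite{T}, of the epigraph of the support function. The restriction of $F$ to $y\times\R$ has two non-torsion summands, and torsion summands in degrees $0,\ldots,n-2$. For generic $y$ each torsion summand accounts for two further normals. So $2n$ concurrent normals would exist if the torsion of all degrees occurred over one point.

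Over the set where the torsion of a given degree vanishes, truncation in this degree splits the normals through $y$ into a lower and an upper part, each of odd total weight. We show that two sets with such splittings cannot cover $\R^n$ (Theorem \ref{condition}). This has the following consequence (Corollary \ref{lower}).

\smallskip
{\em Let $K$ have smooth boundary of positive curvature, and count normals with multiplicity. If $n\geq4$, some interior point lies on $8$ normals. If $n\geq5$, some point of $\R^n$ lies on $10$ normals.}
\smallskip

Three such sets, however, can cover $\R^n$, and this is the source of the counterexample. In every dimension $k\geq 3$ we construct a body for which each point of $\R^k$ has a unique nearest boundary point, or a unique farthest boundary point, or at most $C$ normals, with $C$ independent of $k$. We then add variables twice. Adding $p$ variables costs about $2p$ normals, but only near the points where a prescribed extremum is non-unique or degenerate. After this is done for both extrema, the largest count is close to $2(n-k)+C$.

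{\bf Remark.} The proof of the lower bounds is a cohomological version of Pardon's strategy \cite{P}, which is to derive a retraction of $K$ onto $\partial K$ from a shortage of normals. The sheaf enters that proof through the Morse relations for its torsion. It also indicates where to look for the counterexample, but the verification of the counterexample is elementary and independent of Sec.~\ref{sec:cond}.

{\bf Remark.} We do not find the first dimension in which the conjecture fails. For $n=5$ our point with ten normals is not shown to be interior, so this case is not completely settled. We also do not know whether the number of concurrent normals which can be guaranteed tends to infinity with $n$.

The paper is arranged as follows. Sec.~\ref{sec:gen} fixes the notation, and Sec.~\ref{sec:cond} contains the lower bounds. In Sec.~\ref{sec:main} the counterexample is reduced to two propositions, which are proved in Sec.~\ref{sec:seed} and Sec.~\ref{sec:step}. Appendix 1 contains two lemmas on polynomials. Appendix 2 states the standard results (A1)--(A5) which we use.

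\section{Generalities}\label{sec:gen}

\subsection{Normals as critical points}\label{normals}
We write $B^n$ and $S^{n-1}$ for the closed unit ball and the unit sphere of $\R^n$. For a smooth function $h$ on $S^{n-1}$ (or on $B^n$) and $y\in\R^n$, set
$$
h_y(u):=h(u)-\la y,u\ra .
$$
Let $h$ be the support function of a body $K$ with smooth boundary of positive curvature. The boundary point with outer normal $u$ is $\nabla_S h(u)+h(u)u$, where $\nabla_S$ is the gradient on the sphere. Hence {\em the normal at this point passes through $y$ if and only if $u$ is a critical point of $h_y$ on $S^{n-1}$.} The corank of this critical point is the number of principal radii of curvature equal to $h_y(u)$.

Every smooth function on $S^{n-1}$ becomes the support function of such a body after a large constant is added, and this does not change the critical points. If the function is analytic, so is the boundary.

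\subsection{Multiplicities and simple extrema}\label{mult}
The {\em multiplicity} of a critical point is its Milnor number, that is, the dimension of the local algebra of the gradient. Let $\mu(h,y)\leq\infty$ be the sum of the multiplicities of the critical points of $h_y$ on the sphere.

If $h$ is a polynomial on $\R^n$, these critical points correspond, with the same multiplicities, to the real solutions $(u,\lambda)$ of
\begin{equation}\label{lagr}
\nabla h(u)-y=\lambda u,\qquad |u|^2=1 .
\end{equation}
By (A1) and compactness of the sphere, $\mu(h,y)$ is upper semicontinuous in $(h,y)$ when $h$ varies among polynomials of bounded degree.

We call the global minimum or maximum of $h_y$ on the sphere {\em simple} if it is attained at only one point, and this critical point is non-degenerate. Let $\Sigma_-(h)$ (resp. $\Sigma_+(h)$) be the set of all $y$ for which the minimum (resp. maximum) of $h_y$ is not simple. The condition $y\in\Sigma_\pm(h)$ is closed in $(h,y)$ for the $C^2$ topology. For large $|y|$, locally uniformly in $h$, both extrema are simple and $\mu(h,y)=2$. In particular, the sets $\Sigma_\pm(h)$ are compact. Set
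$$
M(h):=\sup_{y\in\R^n}\mu(h,y),\qquad
M_\pm(h):=\sup_{y\in\Sigma_\pm(h)}\mu(h,y),\qquad
M_0(h):=\sup_{y\in\Sigma_-(h)\cap\Sigma_+(h)}\mu(h,y).
$$

\subsection{Dummy variables}
Given a smooth function $G$ on $\R^k$ and $p\geq1$, define $G^{[p]}$ on $\R^k\times\R^p$ by $G^{[p]}(v,s):=G(v)$. We write the parameter as $(y,z)\in\R^k\times\R^p$.

\begin{Lemma}\label{dummy}
1) If $(y,z)\notin\nabla G(B^k)\times0$, then $\mu(G^{[p]},(y,z))=\mu(G^{[1]},(y,|z|))$.

2) The solutions of (\ref{lagr}) for $G^{[p]}$ and $(y,0)$ with $\lambda\neq0$ have total multiplicity at most $\mu(G,y)$.

3) An extremum of $G^{[p]}_{(y,0)}$ is simple if and only if the corresponding extremum of $G_y$ on $B^k$ is attained at only one point, this point lies on $S^{k-1}$, and it is a non-degenerate critical point of $G_y|_{S^{k-1}}$ with $\lambda\neq0$. This condition does not depend on $p$.
\end{Lemma}

\begin{proof}
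The system (\ref{lagr}) reads
$$
\nabla G(v)-y=\lambda v,\qquad -z=\lambda s,\qquad |v|^2+|s|^2=1 .
$$
It has a solution with $\lambda=0$ only if $(y,z)\in\nabla G(B^k)\times0$. Where $\lambda\neq0$ we can eliminate $s$ without changing multiplicities. The last equation becomes $|v|^2+|z|^2/\lambda^2=1$, which gives 1) and 2).

If $z=0$, a unique extremum point has $s=0$ by symmetry. The Hessian at this point is the direct sum of the Hessian of $G_y|_{S^{k-1}}$ and $-\lambda\,\mathrm{Id}_{\R^p}$. This gives 3).
\end{proof}

\subsection{A sheaf on $\R^n\times\R$}\label{sheaf}
Let $\gf=\Z/2$, $m=n-1$, $S=S^m$, and $h\in C^\infty(S)$. Let $\Gamma\subset\R^n\times S$ consist of all $(y,u)$ such that $u$ is a critical point of $h_y$. Set
$$
F:=Rq_!\,\gf_{\{(y,u,t)\,|\,t\geq h_y(u)\}},\qquad q:\R^n\times S\times\R\to\R^n\times\R .
$$
This is the Fourier transform \cite[Sec.~3.1]{T} of $\gf_{\{u\in S,\ t\geq h(u)\}}$. The stalk of $F$ at $(y,t)$ is the cohomology of $\{h_y\leq t\}$.

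Suppose that $h_y$ has finitely many critical points. For each of them let
$$
b_j(y,u):=\dim H^j\bigl(R\Gamma_{\{h_y\geq h_y(u)\}}\gf_S\bigr)_u,\qquad
P_{y,u}(T):=\sum_j b_j(y,u)T^j .
$$
These numbers are finite by (A2). Hence $F_y:=F|_{y\times\R}$ is constructible, and (A4) gives
$$
F_y\cong\gf_{[\min h_y,\infty)}\oplus\gf_{[\max h_y,\infty)}[-m]\oplus\bigoplus_\alpha\gf_{[t_\alpha,t'_\alpha)}[-j_\alpha],
$$
where the intervals $[t_\alpha,t'_\alpha)$ are bounded and $0\leq j_\alpha\leq m-1$. The last summands are the torsion objects of \cite{T}. Let $\beta_j(y)$ be the number of those with $j_\alpha=j$.

The microlocal stalk $(R\Gamma_{[t,\infty)}F_y)_t$ is the cohomology of the pair $(\{h_y\leq t\},\{h_y<t\})$. So its Poincar\'e polynomial is the sum of $P_{y,u}$ over the critical points of value $t$. A torsion summand of degree $j$ contributes $T^j$ at its left end and $T^{j+1}$ at its right end. Summing over $t$, we get
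\begin{equation}\label{morse}
\sum_u P_{y,u}(T)=1+T^m+(1+T)\sum_{j=0}^{m-1}\beta_j(y)T^j .
\end{equation}
In particular, if $h_y$ is a Morse function, it has $2+2\sum_j\beta_j(y)$ critical points.

\section{Concurrency condition}\label{sec:cond}

In this section $K\subset\R^n$ has smooth boundary of positive curvature, and $h$ is its support function. Call $y$ {\em tame} if $h_y$ has finitely many critical points, all of corank at most $2$.

\begin{Theorem}\label{condition}
1) Suppose that all points of $\R^n$ are tame. Let $j\geq0$ and $j+2\leq l\leq m-2$. Then $\beta_j,\beta_{j+1},\beta_l,\beta_{l+1}$ are simultaneously non-zero at some point.

2) Suppose that all points of $K$ are tame. Let $1\leq l\leq m-2$. Then $\beta_0,\beta_l,\beta_{l+1}$ are simultaneously non-zero at some point of $K$.
\end{Theorem}

\begin{Corollary}\label{lower}
If $n\geq4$, then $\mu(h,y)\geq8$ at some interior point of $K$. If $n\geq5$, then $\mu(h,y)\geq10$ at some point of $\R^n$. If no three principal curvatures coincide at any point of $\partial K$, the same bounds hold for the number of normals without multiplicities.
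\end{Corollary}

Symmetric matrices with a triple eigenvalue have codimension $5$. So for $n=5$ the last hypothesis holds on an open dense set of bodies.

\subsection{Weights}
Let $Y$ be a compact set of tame points, and let $\pi:\Gamma_Y\to Y$ be the part of $\Gamma$ over $Y$. A {\em weight} over $Y$ is a function $w:\Gamma_Y\to\Z$ with the following property. For every $(y,u)\in\Gamma_Y$ and every small ball $O\subset S$ around $u$,
$$
\sum_{u'\in O}w(y',u')=w(y,u)\quad\text{for all $y'\in Y$ close enough to $y$.}
$$
Call $w$ {\em odd} if $\sum_u w(y,u)$ is odd for all $y\in Y$. Let $|w|$ be the closure of $\{w\neq0\}$.

The map $\pi$ is proper with finite fibers. So $\pi_*$ is exact, and $H^*(\Gamma_Y;\gf)=H^*(Y;\pi_*\gf)$. Summation with the weight $w$ is a morphism of sheaves $\pi_*\gf\to\gf_Y$. As for ramified coverings, we obtain a transfer map
$$
\tr_w:H^*(\Gamma_Y;\gf)\to H^*(Y;\gf).
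$$
It commutes with restriction to closed subsets of $Y$, and it can be computed on any closed subset of $\Gamma_Y$ containing $|w|$. Let $\sigma$ generate $H^m(S;\gf)$, and set
$$
a(w):=\tr_w(u^*\sigma)\in H^m(Y;\gf).
$$
If $w$ is the indicator of the graph of a continuous map $f:Y\to S$, then $a(w)=f^*\sigma$.

\begin{Lemma}\label{glue}
Let $w_1,w_2$ be odd weights over $Y_1,Y_2$ with $|w_1|\cap|w_2|=\emptyset$. If $Y_1\cup Y_2$ is convex, then $a(w_1)=0$.
\end{Lemma}

\begin{proof}
Consider the fiber product of $|w_1|$ and $|w_2|$ over $Y_1\cap Y_2$, with its two maps $u_1,u_2$ to $S$. These maps are nowhere equal, so $u_1$ is homotopic to $-u_2$, and $u_1^*\sigma=u_2^*\sigma$. Apply the transfer defined by the product $w_1w_2$. As $w_2$ is odd, it sends $u_1^*\sigma$ to $a(w_1)$. Likewise it sends $u_2^*\sigma$ to $a(w_2)$.

Thus $a(w_1)$ and $a(w_2)$ agree on $Y_1\cap Y_2$. By the Mayer--Vietoris sequence they come from a class in $H^m(Y_1\cup Y_2;\gf)=0$.
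\end{proof}

\subsection{Truncation}
Let $Y$ be a compact set of tame points. For $0\leq j\leq m-1$, let $V_j:=\{y\in Y\,|\,\beta_j(y)=0\}$. Over $V_j$ define
$$
L_j:=\sum_{i\leq j}(-1)^ib_i,\qquad H_j:=\sum_{i>j}(-1)^ib_i .
$$

\begin{Lemma}\label{trunc}
1) The function $\beta_j$ is lower semicontinuous, so that $V_j$ is closed.

2) $L_j$ and $H_j$ are odd weights over $V_j$.

3) Over $V_j\cap V_{j+1}$ we have $L_j=L_{j+1}$ and $H_j=H_{j+1}$.

4) If $j<l$, then $|L_j|\cap|H_l|=\emptyset$.
\end{Lemma}

\begin{proof}
Let $y'$ be close to $y$. By (A3), for each critical point $u$ of $h_y$ we have
\begin{equation}\label{local}
\sum_{u'\text{ near }u}P_{y',u'}=P_{y,u}+(1+T)Q_u,
\end{equation}
where $Q_u$ has non-negative coefficients $Q_{u,j}$. Comparing with (\ref{morse}), we get $\beta_j(y')=\beta_j(y)+\sum_uQ_{u,j}$. This proves 1).

If $y'\in V_j$, then all $Q_{u,j}$ vanish. Truncate (\ref{local}) in degree $j$ and put $T=-1$. This shows that $L_j$ and $H_j$ are weights. The same operation applied to (\ref{morse}) shows that their sums over a fiber are $1$ and $(-1)^m$. This proves 2).

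Over $V_j\cap V_{j+1}$ the coefficient of $T^{j+1}$ in (\ref{morse}) is zero. Hence all $b_{j+1}$ vanish, which proves 3).

Suppose that $(y,u)\in|L_j|\cap|H_l|$. Let $i$ be the index and $c\leq2$ the corank of $u$. By (A2), only the degrees $i,\ldots,i+c$ occur in $P_{y',u'}$ for $(y',u')$ near $(y,u)$. Therefore $i\leq j$ and $i+c\geq l+1$. This forces $i=j$, $l=j+1$ and $c=2$. So near $(y,u)$ we have $L_j=(-1)^jb_j$ and $H_l=(-1)^jb_{j+2}$.

Each of these two weights has constant sign near $(y,u)$, and takes non-zero values arbitrarily close to $(y,u)$. Hence $b_j(y,u)\neq0$ and $b_{j+2}(y,u)\neq0$. By (A2), the reduced function then has both a local minimum and a local maximum at its isolated critical point. This is impossible, and 4) follows.
\end{proof}

\subsection{Proof of Theorem \ref{condition}}
1) Let $Y$ be a large ball centered at $0$. Set $Y_1:=V_j\cup V_{j+1}$ and $Y_2:=V_l\cup V_{l+1}$. If the assertion fails, then $Y=Y_1\cup Y_2$.

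By Lemma \ref{trunc}, $L_j$ and $L_{j+1}$ glue to an odd weight $w_1$ over $Y_1$, while $H_l$ and $H_{l+1}$ glue to an odd weight $w_2$ over $Y_2$. Moreover, $|w_1|\cap|w_2|=\emptyset$. So $a(w_1)=0$ by Lemma \ref{glue}.

For $y\in\partial Y$ the function $h_y$ has just two critical points, both non-degenerate. Hence $\partial Y\subset Y_1$, and over $\partial Y$ the weight $w_1$ is the indicator of the minimum point. This point is close to $y/|y|$, so it defines a map $\partial Y\to S$ of degree one. Thus $a(w_1)\neq0$, a contradiction.

2) Take $Y=K$, $Y_1:=V_0\cup\partial K$, and $Y_2,w_2$ as above. If the assertion fails, then $Y=Y_1\cup Y_2$.

For $y\in V_0$ the minimum point of $h_y$ is unique by (\ref{morse}). For $y\in\partial K$ it is the outer normal at $y$, and it is unique and non-degenerate. So the minimum point depends continuously on $y\in Y_1$. Let $w_1$ be the indicator of its graph.

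Over $V_0$ we have $w_1=L_0$. Near a non-degenerate minimum, $w_2$ vanishes. Together with Lemma \ref{trunc}, 4), this gives $|w_1|\cap|w_2|=\emptyset$. Thus $a(w_1)=0$, whereas the Gauss map $\partial K\to S$ has degree one. \qed

\subsection{Proof of Corollary \ref{lower}}
Let $n\geq5$, and suppose that all points are tame. Apply part 1) of the theorem with $j=0$, $l=2$. By Lemma \ref{trunc}, 1), the points so obtained form an open set. By Sard's theorem it contains a point $y$ such that $h_y$ is a Morse function. By (\ref{morse}), $h_y$ has at least $10$ critical points.

Let $n\geq4$, and suppose that all interior points are tame. Apply part 2), with $l=1$, to the body with support function $h-\delta$ for a small $\delta>0$. This body lies in the interior of $K$ and has the same normals. As before, we get an interior point with $8$ normals.

It remains to consider a point $y$ which is not tame. If $h_y$ has infinitely many critical points, we are done. Otherwise there is a critical point of corank at least $3$, which requires three equal principal curvatures. By (A1) its multiplicity is at least $2^3$. If it is not an extremum, the two extrema bring the total to $10$. If it is an extremum, the cubic terms of the reduced function vanish, and its multiplicity is at least $3^3$. \qed

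\section{Convex bodies with few concurrent normals}\label{sec:main}

We now turn to the main result.

\begin{Theorem}\label{main}
For every $d$ there is an $n_0$ with the following property. For each $n\geq n_0$ there is a convex body in $\R^n$, with real analytic boundary of positive curvature, such that every point of $\R^n$ lies on at most $2n-d$ of its normals, even counted with multiplicity.
\end{Theorem}

We deduce it from two propositions.

\begin{Proposition}\label{seed}
There is a constant $C$ such that for every $k\geq3$ there is a polynomial $\phi$ on $\R^k$ with $M_0(\phi)\leq C$.
\end{Proposition}

\begin{Proposition}\label{step}
Let $\phi$ be a polynomial on $\R^k$, $k\geq2$. For all sufficiently large $p$:

1) there is a polynomial $h$ on $\R^{k+p}$ with $M(h)\leq2p+2+M_-(\phi)$;

2) there is a polynomial $h$ on $\R^{k+p}$ with $M_+(h)\leq2p+2+M_0(\phi)$.
\end{Proposition}

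\subsection{Proof of Theorem \ref{main}}
Choose $k\geq3$ with $2k\geq C+4+d$, and take $\phi$ from Proposition \ref{seed}. Proposition \ref{step}, 2) gives a number $p$ and a polynomial $\psi$ on $\R^{k+p}$ with
$$
M_-(-\psi)=M_+(\psi)\leq2p+2+C .
$$
Apply Proposition \ref{step}, 1) to $-\psi$. For all large $q$ we get a polynomial $h$ on $\R^n$, $n=k+p+q$, with
$$
M(h)\leq2q+2p+4+C=2n-2k+4+C\leq2n-d .
$$
By Sec.~\ref{normals}, the sum of $h|_{S^{n-1}}$ and a large constant is the support function of the required body. \qed

\section{Proof of Proposition \ref{seed}: removing a saddle}\label{sec:seed}

For a smooth function $g$ on $\R^2$, call an extremum of $g_y$ on the disc $B^2$ {\em simple} if it satisfies the condition of Lemma \ref{dummy}, 3). We will find $g$ with the following property:
\begin{equation}\label{star}
\text{for every $y\in\nabla g(B^2)$, at least one of the two extrema of $g_y$ on $B^2$ is simple.}
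\end{equation}

\subsection{The standard saddle}
Let $g^0(v):=v_1v_2$, and let $I:=[0,1]\times0$. The function $g^0$ vanishes on $I$, and $I$ meets the unit circle only at $e=(1,0)$.

\begin{Lemma}\label{saddle}
If $y\neq0$, then one of the extrema of $g^0_y$ on $B^2$ is simple and is attained outside $I$. If $y=0$, then all points of global extremum lie outside $I$.
\end{Lemma}

\begin{proof}
Write $g^0(v)=\frac12\la Av,v\ra$, where $A(v_1,v_2)=(v_2,v_1)$. The function $g^0_y$ is harmonic and non-constant, so its extrema are attained only on the circle.

Let $v$ be a minimum point. Then $y=(A+\rho)v$ for some $\rho\in\R$, and for every $v'$ on the circle
$$
g^0_y(v')-g^0_y(v)=\tfrac12\la(A+\rho)(v'-v),v'-v\ra .
$$
The eigenvalues of $A$ are $\pm1$. Hence $\rho\geq1$, and the minimum is simple if $\rho>1$. If $\rho=1$, then $y_1=y_2$. If $v=e$, then $y=(\rho,1)$. Consequently, the minimum is simple and attained outside $I$ whenever $y\neq0$ and $y_1y_2\leq0$.

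At a maximum point we have, in the same way, $y=(A-\rho)v$ with $\rho\geq1$. If $\rho=1$, then $y_1=-y_2$. If $v=e$, then $y=(-\rho,1)$. So the maximum is simple and attained outside $I$ whenever $y\neq0$ and $y_1y_2\geq0$.

For $y=0$ the extremum points are $(\pm1,\pm1)/\sqrt2$.
\end{proof}

\subsection{Pushing the saddle out of the disc}
For $\delta>0$ choose a diffeomorphism $\Psi_\delta$ of $\R^2$, supported in the $\delta$-neighborhood of $I$, such that $\Psi_\delta(0)\notin B^2$. Set
$$
g^\delta:=g^0\circ\Psi_\delta^{-1}.
$$
The only critical point of $g^\delta$ is $\Psi_\delta(0)$, so $0\notin\nabla g^\delta(B^2)$. We have $g^\delta=g^0$ outside the $\delta$-neighborhood of $I$. Since $g^0|_I=0$, we also have $g^\delta\to g^0$ uniformly as $\delta\to0$.

\begin{Lemma}
For small $\delta$, the function $g^\delta$ satisfies (\ref{star}).
\end{Lemma}

\begin{proof}
It suffices to show that $g^\delta_y$ has a simple extremum for every $y\neq0$. To treat large $y$ as well, consider the compact set
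$$
\Theta:=\{(\alpha,y)\in\R\times\R^2\,|\,\alpha\geq0,\ \alpha^2+|y|^2=1\}
$$
and the functions $f^\delta_\theta:=\alpha g^\delta-\la y,\cdot\ra$, where $\theta=(\alpha,y)\in\Theta$. Let $\theta_0:=(1,0)$. For $\theta\neq\theta_0$, one of the extrema of $f^0_\theta$ is simple and attained outside $I$. For $\alpha>0$ this is Lemma \ref{saddle}. For $\alpha=0$ both extrema are simple and they are attained at opposite points of the circle.

We use the following observation. Suppose that the minimum of $f^0_\theta$ is attained only outside $I$. Then, on a fixed neighborhood of $I$, the function $f^0_\theta$ exceeds its minimum by a positive constant. Hence, for all $\theta'$ near $\theta$ and all small $\delta$, the functions $f^\delta_{\theta'}$ and $f^0_{\theta'}$ have the same minimum points and coincide near them. The same holds for the maximum.

Now let $\theta\neq\theta_0$. Simplicity is an open condition. So the observation gives a neighborhood of $\theta$ on which $f^\delta_{\theta'}$ has a simple extremum, for all small $\delta$.

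At $\theta_0$ the observation applies to both extrema. It gives a neighborhood of $\theta_0$ on which, for small $\delta$, every simple extremum of $f^0_{\theta'}$ is a simple extremum of $f^\delta_{\theta'}$. There is such an extremum for every $\theta'\neq\theta_0$.

Finitely many of these neighborhoods cover $\Theta$, and the lemma follows.
\end{proof}

\subsection{End of the proof}
The set $\nabla g(B^2)$ is compact and simplicity is open. So (\ref{star}) is an open condition on $g\in C^2(B^2)$, and it holds for some polynomial $g$. By Lemma \ref{finite} we may also assume that
$$
C:=M(g^{[1]})<\infty .
$$

Let $k\geq3$ and $\phi:=g^{[k-2]}$. By (\ref{star}) and Lemma \ref{dummy}, 3), the set $\Sigma_-(\phi)\cap\Sigma_+(\phi)$ does not meet $\nabla g(B^2)\times0$. By Lemma \ref{dummy}, 1), we have $\mu(\phi,\cdot)\leq C$ on this set. This proves Proposition \ref{seed}. \qed

\section{Proof of Proposition \ref{step}: adding variables}\label{sec:step}

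Let $G$ be a polynomial on $\R^k$ with $\Hess G>0$ on $B^k$. For $\ve\geq 0$ consider the polynomial
$$
h^\ve(v,s):=G(v)+\frac12\sum_{j=1}^p\alpha_js_j^2,\qquad\alpha_j:=\ve j,
$$
on $\R^k\times\R^p$. For the parameter $(y,z)$, the system (\ref{lagr}) is
\begin{equation}\label{system}
\nabla G(v)-\lambda v=y,\qquad(\alpha_j-\lambda)s_j=z_j\quad(1\leq j\leq p),\qquad|v|^2+|s|^2=1 .
\end{equation}

\subsection{Solutions with small $\lambda$}
The following lemma adapts the classical count of the normals of an ellipsoid by means of the secular equation.

\begin{Lemma}\label{secular}
There is a $c>0$, depending only on $G$, with the following property. If $0<\ve p<c$, then for every $(y,z)$ the real solutions of (\ref{system}) with $|\lambda|\leq c$ have total multiplicity at most $2p+2$.
\end{Lemma}

\begin{proof}
1) {\em Eliminating $v$.} Choose $c_0>0$ with $\Hess G\geq2c_0$ on $B^k$, and let $c\leq c_0$. For $|\lambda|\leq c$ the function $G(v)-\lambda|v|^2/2$ has positive definite Hessian on $B^k$. So the first equation has at most one solution $v(\lambda)\in B^k$. This solution is analytic in $\lambda$ and satisfies
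$$
v'=(\Hess G(v)-\lambda)^{-1}v .
$$
Set $R(\lambda):=1-|v(\lambda)|^2$. Then $R'=-2\la v,(\Hess G-\lambda)^{-1}v\ra$. Hence there are constants $a,b>0$, depending only on $G$ and $c_0$, such that
\begin{equation}\label{Rbounds}
R'\leq-a(1-R),\qquad|R''|\leq b .
\end{equation}
In particular, $v(\lambda)$ stays in $B^k$ when $\lambda$ decreases. So the set $J\subset[-c,c]$ on which $v(\lambda)$ exists is an interval, possibly empty, and $R$ is non-increasing on $J$.

Where $R>0$ we have $(\log R)''=R''/R-(R'/R)^2$. If $R\geq1/2$, this is at most $2b$. If $R\leq1/2$, it is at most $b/R-a^2/(4R^2)\leq b^2/a^2$. Fix $c$ so small that $1/(2c^2)>\max(2b,b^2/a^2)$. Then
\begin{equation}\label{logR}
(\log R)''<\frac1{2c^2}.
\end{equation}

2) {\em The secular equation.} Let $r$ be the number of indices $j$ with $z_j\neq0$, and set
$$
W(\lambda):=\sum_{z_j\neq0}\frac{z_j^2}{(\alpha_j-\lambda)^2}.
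$$
We claim that $W-R$ has at most $2r+2$ zeros in $J$, counted with multiplicity.

If $r=0$, then $W=0$, and by (\ref{Rbounds}) there is at most one zero, which is simple. Let $r>0$. Then all zeros lie in the interval $\{R>0\}$. Write $W=\sum e^{f_j}$, where $f_j=\log z_j^2-2\log|\alpha_j-\lambda|$. As $|\alpha_j-\lambda|\leq2c$, we have $f_j''\geq1/(2c^2)$. With $\pi_j:=e^{f_j}/W$, we get
$$
(\log W)''=\sum\pi_jf_j''+\sum\pi_j(f_j')^2-\Bigl(\sum\pi_jf_j'\Bigr)^2\geq\frac1{2c^2}.
$$
By (\ref{logR}), $\log(W/R)$ has a positive second derivative. The poles of $W$ cut $\{R>0\}$ into at most $r+1$ intervals. On each of them there are at most two zeros, counted with multiplicity. This proves the claim.

3) {\em The count.} If $\lambda$ differs from all $\alpha_j$, we can eliminate $v$ and $s$, and (\ref{system}) becomes $W(\lambda)=R(\lambda)$. So these solutions correspond to zeros of $W-R$, with the same multiplicities.

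A solution with $\lambda=\alpha_j$ requires $z_j=0$. Near such a solution we eliminate $v$ and all $s_i$ with $i\neq j$. What remains is
$$
(\lambda-\alpha_j)s_j=0,\qquad s_j^2+W(\lambda)-R(\lambda)=0 .
$$
If $(W-R)(\alpha_j)\neq0$, there are at most two real solutions with $\lambda=\alpha_j$, and they are simple. If $W-R$ has a zero of order $\nu$ at $\alpha_j$, there is one such solution, of multiplicity $\nu+2$.

Thus each of the $p-r$ indices with $z_j=0$ adds at most $2$ to the number of zeros of $W-R$. The total is at most $2r+2+2(p-r)=2p+2$.
\end{proof}

\subsection{Choosing $G$}
We prove both parts of the proposition together. In case 1) let $N:=M_-(\phi)$, and in case 2) let $N:=M_0(\phi)$. We may assume that $N<\infty$. For a polynomial $G$ on $\R^k$, set
$$
X(G):=\begin{cases}
\{y\in\R^k\,|\,\mu(G,y)>N\}&\text{in case 1),}\\
\{y\in\Sigma_+(G)\,|\,\mu(G,y)>N\}&\text{in case 2).}
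\end{cases}
$$
This set depends only on $G|_{S^{k-1}}$. By Sec.~\ref{mult}, the condition $y\in X(G)$ is closed in $(G,y)$, for $G$ of bounded degree. By the choice of $N$, we have $X(\phi)\cap\Sigma_-(\phi)=\emptyset$.

Apply Lemma \ref{convex} to the neighborhood $\R^k\setminus X(\phi)$ of $\Sigma_-(\phi)$. We get a polynomial $G$ such that
\begin{equation}\label{choice}
\Hess G>0\text{ on }B^k,\qquad\nabla G(B^k)\cap X(G)=\emptyset .
\end{equation}
Both conditions survive small perturbations of bounded degree. So, by Lemma \ref{finite}, we may also assume that $M(G^{[1]})<\infty$.

\subsection{End of the proof}
Fix any $p$ with $2p\geq M(G^{[1]})$. We claim that $h=h^\ve$ has the required property for small $\ve>0$.

Suppose not. Then there are $\ve_\nu\to0$ and parameters $(y_\nu,z_\nu)$ with
\begin{equation}\label{bad}
\mu\bigl(h^{\ve_\nu},(y_\nu,z_\nu)\bigr)>2p+2+N ,
\end{equation}
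where in case 2) we also have $(y_\nu,z_\nu)\in\Sigma_+(h^{\ve_\nu})$. These parameters are bounded by Sec.~\ref{mult}, so we may assume that they converge to some $(y,z)$. Note that $h^{\ve_\nu}\to h^0=G^{[p]}$.

a) Let $(y,z)\notin\nabla G(B^k)\times0$. By Lemma \ref{dummy}, 1), we have $\mu(h^0,(y,z))\leq M(G^{[1]})\leq2p$. This contradicts (\ref{bad}), by semicontinuity.

b) Let $z=0$ and $y\in\nabla G(B^k)$. We first show that $\mu(G,y)\leq N$. In case 1) this follows from (\ref{choice}). In case 2) it follows from (\ref{choice}) once we know that $y\in\Sigma_+(G)$.

So consider case 2), and suppose that the maximum of $G_y$ on $S^{k-1}$ is simple and attained at $u$. By strict convexity, $u$ is the only maximum point of $G_y$ on $B^k$, and $\lambda=\la\nabla G(u)-y,u\ra>0$. By Lemma \ref{dummy}, 3), $(y,0)\notin\Sigma_+(h^0)$. This is impossible, because $(y_\nu,z_\nu)\in\Sigma_+(h^{\ve_\nu})$ and this condition is closed.

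Thus $\mu(G,y)\leq N$ in both cases. Now consider the solutions of (\ref{system}) for $\ve_\nu$ and $(y_\nu,z_\nu)$, with $\nu$ large. By Lemma \ref{secular}, those with $|\lambda|\leq c$ have total multiplicity at most $2p+2$. The others can accumulate only at solutions for $h^0$ and $(y,0)$ with $\lambda\neq0$. By Lemma \ref{dummy}, 2) and (A1), they have total multiplicity at most $N$. This contradicts (\ref{bad}).

Proposition \ref{step} is proved. \qed

\section{Appendix 1: two lemmas on polynomials}

Throughout this appendix $k\geq2$, $B=B^k$, and $S=S^{k-1}$.

\subsection{Finiteness}

\begin{Lemma}\label{finite}
For every polynomial $G$ on $\R^k$ there is a polynomial $D$ such that $M((G+\eta D)^{[1]})<\infty$ for all $\eta\neq0$.
\end{Lemma}

\begin{proof}
Let $D$ be a generic real form of degree greater than $\max(\deg G,2)$. By Bertini's theorem, the complex projective hypersurface $\{D=0\}$ is smooth and transversal to the quadric $\{v\cdot v=0\}$. Here the dot denotes the complex bilinear product.

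Fix $y\in\R^{k+1}$, and let $h=(G+\eta D)^{[1]}$. The complex critical points of $h_y$ form the algebraic set
$$
\{u\in\C^{k+1}\,|\,u\cdot u=1,\ (\nabla h(u)-y)\wedge u=0\}.
$$
If this set is infinite, it is unbounded. A limit direction $u=(v,s)\neq0$ satisfies $u\cdot u=0$ and $(\nabla D(v),0)\wedge u=0$. The first equation gives $v\neq0$, so $\nabla D(v)\neq0$. The second equation then shows that $s=0$ and that $\nabla D(v)$ is proportional to $v$. Now $v\cdot v=0$, and $D(v)=0$ by Euler's identity. This contradicts transversality.

So the set is finite, and $\mu(h,y)<\infty$ for all $y$. The function $\mu(h,\cdot)$ is upper semicontinuous and equals $2$ outside a compact set. Hence it is bounded.
\end{proof}

\subsection{Convex extension}

\begin{Lemma}\label{convex}
Let $\phi$ be a polynomial on $\R^k$, and let $U$ be an open neighborhood of $\Sigma:=\Sigma_-(\phi)$. There is a polynomial $G$ such that $G=\phi$ on $S$, $\Hess G>0$ on $B$, and $\nabla G(B)\subset U$.
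\end{Lemma}

\begin{proof}
We smooth the convex envelope of $\phi|_S$ by the usual regularized maximum construction, keeping track of the gradient.

1) {\em Rays.} Let $u\in S$. It is a critical point of $\phi_y|_S$ precisely when $y=\nabla\phi(u)+\rho u$ for some $\rho\in\R$. Increasing $\rho$ adds to $\phi_y$ a constant and a positive multiple of $1-\la u,\cdot\ra$. So there is a number $\rho_0(u)$ such that $u$ is a global minimum point precisely when $\rho\geq\rho_0(u)$, and the minimum is simple when $\rho>\rho_0(u)$. Put $y(u):=\nabla\phi(u)+\rho_0(u)u$.

2) {\em The envelope.} The function $\ell(y):=-\min_S\phi_y$ is convex, and $\ell(y)-|y|$ is bounded. Outside $\Sigma$ it is smooth, and its gradient is the minimum point, which is a unit vector. Consider its Legendre transform
$$
\ell^*(v)=\sup_y\bigl(\la y,v\ra-\ell(y)\bigr).
$$
For $|v|<1$ the supremum is attained, and only at points of $\Sigma$. These points form the subdifferential $\partial\ell^*(v)$. On $S$ we have $\ell^*=\phi$, by 1).

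Define a convex function on $\R^k$ by
$$
E(v):=\max_{y\in\Sigma}\bigl(\la y,v\ra-\ell(y)\bigr).
$$
It equals $\ell^*$ on the open ball. The closed convex function $\ell^*$ is continuous along the radii of $B$, so $E=\ell^*=\phi$ on $S$. For $u\in S$, the maximum defining $E(u)$ is attained at those $y\in\Sigma$ for which $u$ minimizes $\phi_y$. By 1), the only possibility is $y=y(u)$. Thus
$$
\partial E(v)\subset\Sigma\quad(v\in B),\qquad\partial E(u)=\{y(u)\}\quad(u\in S).
$$
By (A5), $y(u)$ and $\rho_0(u)$ are continuous in $u$.

3) {\em A collar.} Choose $\eta>0$ such that the $3\eta$-neighborhood of $\Sigma$ lies in $U$. Choose a smooth function $\rho$ on $\R^k$ with $0<\rho-\rho_0<\eta$ on $S$. With $q(v):=(|v|^2-1)/2$, set
$$
G_0:=\phi+\rho q+\Lambda q^2 .
$$
For $u\in S$ we have $G_0(u)=\phi(u)$ and $\nabla G_0(u)=y(u)+(\rho-\rho_0)(u)\,u$. The restriction of $\Hess G_0(u)$ to $u^\perp$ is the Hessian at $u$ of $\phi_y|_S$ for $y=\nabla G_0(u)$. It is positive definite by 1). The term $\Lambda q^2$ adds $2\Lambda\,u\otimes u$ to the Hessian. Hence, for large $\Lambda$, $\Hess G_0>0$ along $S$.

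By (A5) and compactness, there is a collar $Z=\{1-\delta\leq|v|\leq1\}$ on which:

--- $\Hess G_0>0$;

--- $\nabla G_0(v)$ and $\partial E(v)$ lie within $2\eta$ of $y(v/|v|)$;

--- $\la\nabla G_0(v)-\xi,v\ra>0$ for all $\xi\in\partial E(v)$.

The last property and the equality $G_0=E$ on $S$ give $G_0<E$ on the inner boundary $S'$ of $Z$. Choose $\kappa>0$ with $G_0<E-\kappa$ on $S'$.

4) {\em Gluing.} Let $\chi_\theta$ be a non-negative mollifier of radius $\theta$, and set
$$
G_1:=E*\chi_\theta+\theta|v|^2-\kappa .
$$
Then $\Hess G_1>0$, and $G_1\to E-\kappa$ locally uniformly as $\theta\to0$. So for small $\theta$ we have $G_1>G_0$ on $S'$ and $G_1<G_0$ on $S$. By (A5) we may also assume that $\nabla G_1(B)\subset U$, and that $\nabla G_1(v)$ lies within $3\eta$ of $y(v/|v|)$ for $v\in Z$.

Let $\omega$ be a smooth convex function on $\R$, equal to $|x|$ outside a very small interval around $0$. Then $|\omega'|\leq1$. Set
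$$
G_2:=\tfrac12\bigl(G_0+G_1+\omega(G_0-G_1)\bigr)\ \text{ on }Z,\qquad G_2:=G_1\ \text{ on }B\setminus Z .
$$
This function is smooth on $B$ and equals $\phi$ on $S$. On $Z$ its gradient is a convex combination of $\nabla G_0$ and $\nabla G_1$, and its Hessian is at least the same combination of the two Hessians. Hence $\Hess G_2>0$ on $B$, and $\nabla G_2(B)\subset U$.

Finally, write $G_2=\phi+qf$ with $f$ smooth on $B$. Replacing $f$ by a polynomial which is sufficiently close to it in $C^2(B)$, we get the required $G$.
\end{proof}

\section{Appendix 2: standard results used in the paper}

\subsection*{(A1) Multiplicities} (\cite[\S5]{AGV}, \cite[Sec.~12.4]{Fu}.) An isolated complex solution of a square polynomial system has finite multiplicity $r$. It has a neighborhood in which the complex solutions of every sufficiently close system of bounded degree have total multiplicity $r$. So the real solutions there have total multiplicity at most $r$.

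The multiplicity of a solution is at least the product of the orders of vanishing of the equations. The same bound holds for smooth systems, since a finite multiplicity is determined by a finite jet.

\subsection*{(A2) Isolated critical points} (\cite{GM}, \cite[Ch.~I]{Ch}.) Near an isolated critical point of index $i$ and corank $c$, a smooth function is, in suitable coordinates, the sum of a constant, a non-degenerate quadratic form of index $i$, and a {\em reduced function} of the $c$ other variables with zero $2$-jet. The reduced function has the same multiplicity as the original one.

The local Poincar\'e polynomial is $T^iP(T)$, where $P$ is that of the reduced function. The polynomial $P$ has finite coefficients and degree at most $c$. Its constant term is non-zero if and only if the reduced function has a local minimum, and then $P=1$. Its coefficient of $T^c$ is non-zero if and only if the reduced function has a local maximum, and then $P=T^c$.

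\subsection*{(A3) The local Morse relation} (\cite[Ch.~I]{Ch}.) Let $u$ be an isolated critical point of a smooth function $f$, with local Poincar\'e polynomial $P_u$. Let $f'$ be sufficiently $C^1$-close to $f$ and have finitely many critical points $u'$ near $u$. Then $\sum P_{u'}=P_u+(1+T)Q$, where $Q$ has non-negative coefficients.

\subsection*{(A4) Sheaves on the line} (See \cite{KS}.) A bounded complex of sheaves of vector spaces on $\R$, constructible with respect to a finite stratification, is a finite sum of shifted constant sheaves on intervals. If its microsupport lies in $\{\tau\geq0\}$, as is the case for $F_y$, these intervals are closed at a finite left end and open at the right end.

\subsection*{(A5) Subdifferentials} (\cite[\S24]{R}.) Let $E_\nu$ be finite convex functions on $\R^k$ which converge pointwise to a finite convex function $E$. Let $v_\nu\to v$ and $\xi_\nu\in\partial E_\nu(v_\nu)$. Then the distance from $\xi_\nu$ to $\partial E(v)$ tends to zero.

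\begin{thebibliography}{CFG}

\bibitem[AGV]{AGV} V. I. Arnold, S. M. Gusein-Zade, A. N. Varchenko, Singularities of Differentiable Maps, Vol. I, Birkh\"auser, 1985.

\bibitem[Ch]{Ch} K.-C. Chang, Infinite Dimensional Morse Theory and Multiple Solution Problems, Birkh\"auser, 1993.

\bibitem[CFG]{CFG} H. T. Croft, K. J. Falconer, R. K. Guy, Unsolved Problems in Geometry, Springer, 1991.

\bibitem[Fu]{Fu} W. Fulton, Intersection Theory, Springer, 1984.

\bibitem[GP]{GP} A. Grebennikov, G. Panina, A note on the concurrent normal conjecture, Acta Math. Hungar. {\bf 167} (2022).

\bibitem[GM]{GM} D. Gromoll, W. Meyer, On differentiable functions with isolated critical points, Topology {\bf 8} (1969), 361--369.

\bibitem[H1]{H1} E. Heil, Existenz eines 6-Normalenpunktes in einem konvexen K\"orper, Arch. Math. {\bf 32} (1979), 412--416.

\bibitem[H2]{H2} E. Heil, Concurrent normals and critical points under weak smoothness assumptions, Ann. New York Acad. Sci. {\bf 440} (1985), 170--178.

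\bibitem[KS]{KS} M. Kashiwara, P. Schapira, Persistent homology and microlocal sheaf theory, J. Appl. Comput. Topol. {\bf 2} (2018), 83--113.

\bibitem[MM]{MM} Y. Martinez-Maure, On the concurrent normals conjecture for convex bodies, Mathematika {\bf 68} (2022).

\bibitem[P]{P} J. Pardon, Concurrent normals to convex bodies and spaces of Morse functions, Math. Ann. {\bf 352} (2012), 55--71.

\bibitem[R]{R} R. T. Rockafellar, Convex Analysis, Princeton University Press, 1970.

\bibitem[T]{T} D. Tamarkin, Microlocal condition for non-displaceability, in: Algebraic and Analytic Microlocal Analysis, Springer, 2018, 99--223; arXiv version 2008.

\bibitem[Z]{Z} T. Zamfirescu, Points on infinitely many normals to convex surfaces, J. Reine Angew. Math. {\bf 350} (1984), 183--187.

\end{thebibliography}

\end{document}
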